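\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\dg}{\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Asymptotic stability of the Fermi sea for the Hartree equation with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

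\begin{abstract}
We prove that the Fermi gas at zero temperature is nonlinearly asymptotically stable for the three-dimensional Hartree equation with unscreened Coulomb repulsion, at every density. A small neutral perturbation splits into freely moving particles and holes and an undamped plasma wave, and the electric field decays by dispersion. The proof uses the fact that the Fermi sea is a projection, together with spherically averaged Strichartz estimates that hold up to the frequency where the plasmon enters the particle-hole continuum.
\end{abstract}

\section{Introduction}

The Hartree equation for electrons moving in a uniform positive background in $\RR^3$ is
\begin{equation}\label{Hartree}
\begin{cases}
i\partial_t\gamma=[-\Delta+V,\gamma],\qquad -\Delta V=g(\rho_\gamma-n_0),\\
\gamma|_{t=0}=\gamma_0 .
\end{cases}
\end{equation}
The unknown $\gamma(t)$ is a bounded self-adjoint operator on $L^2(\RR^3)$ with density $\rho_\gamma(t,x)=\gamma(t,x,x)$, and $g>0$. The ground state is the Fermi sea
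\[
\Pi=\one_{\{-\Delta\le1\}},\qquad n_0=\rho_\Pi=\frac1{6\pi^2}.
\]
We have scaled the Fermi momentum to one. This divides $g$ by the Fermi momentum, so the range $0<g<\infty$ covers all densities. We ask whether a perturbed Fermi sea returns to equilibrium.

Without the background, the Coulomb problem is now well understood. Nguyen and You \cite{NY} proved modified scattering for small data of infinite rank. Exchange terms were included in \cite{KLYY}, and large repulsive data of rank one were treated in \cite{Xie}. The scattering theory at positive density begins with Lewin and Sabin \cite{LS1,LS2} and continues in \cite{CHP,CdS,Hadama,You,NYHF}, among other works. In particular, Hadama \cite{Hadama} reached zero temperature. These results concern short-range interactions, under stability conditions that keep the dielectric function away from zero.

For the Coulomb interaction that condition fails. The dielectric function of the Fermi sea vanishes on a real curve $\tau=\pm\omega(k)$, $|k|\le k_c$, and the corresponding modes are the plasmons of Bohm and Pines \cite{BP} and Lindhard \cite{Lindhard}. The work closest to ours is that of Nguyen and You \cite{NYplasmons}. They showed for the linearized equation that plasmons are undamped below the survival threshold $k_c$ and disperse like Klein--Gordon waves. Further linear results are in \cite{BGLN,Dan}. In classical kinetic theory, nonlinear damping with an unscreened force in the whole space is known near the Poisson equilibrium \cite{IPWW,IN}, which has no undamped modes. See also \cite{Nguyen} for the Vlasov--Klein--Gordon system. To our knowledge, the nonlinear problem for \eqref{Hartree} has remained open. We solve it here for neutral perturbations, with no symmetry assumption and no restriction on $g$.

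\subsection{Main result}

Let $\fS^1$ and $\fS^2$ be the trace and Hilbert--Schmidt classes. We use $\widehat f(\tau,k)=\iint e^{i(\tau t-k\cdot x)}f\,dxdt$, with the same notation for the transform in $x$ alone. The kernel of an operator $Y$ in momentum space is $\widehat Y(p,q)$, and we always write
\[
k=p-q,\qquad E=|p|^2-|q|^2 .
\]
Set $Y^{\od}=\Pi Y\Pi^\perp+\Pi^\perp Y\Pi$ and $Y^{\dg}=Y-Y^{\od}$. If $Y^{\od}\in\fS^2$ and $Y^{\dg}\in\fS^1$, the density $\rho[Y]$ is well defined by $\widehat{\rho[Y]}(k)=\int\widehat Y(q+k,q)\,dq$. The rotation fields $\Omega=x\times\nabla$ act on operators by commutation.

We take initial data of the form
\begin{equation}\label{data}
\gamma_0=\Pi+B+\sum_js_j|f_j\rangle\langle f_j|,\qquad s_j=\pm1,
\end{equation}
where $\Pi+B$ is an orthogonal projection. With $\rho_0=\rho[\gamma_0-\Pi]$ and $\rho_1=\rho[[-\Delta,\gamma_0]]$, their size is
\begin{equation}\label{eps}
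\begin{aligned}
\varepsilon=\sum_{|\alpha|\le3}\Big\{&\|\langle\nabla\rangle\Omega^\alpha B\|_{\fS^2}
+\sup_k\|\widehat{\Omega^\alpha B}(\cdot+k,\cdot)\|_{L^2}\\
&+\sum_j\|\Omega^\alpha f_j\|_{H^1}^2
+\sum_{l=0,1}\big\||k|^{-2}\widehat{\Omega^\alpha\rho_l}\big\|_{L^2(|k|\le1)}\Big\}.
\end{aligned}
\end{equation}
For localized data, finiteness of the last term means that the total charge is zero. Thus $\gamma_0-\Pi$ may be any self-adjoint operator with Schwartz kernel and zero trace. Another example is the kicked Fermi sea $e^{i\phi(x)}\Pi e^{-i\phi(x)}$, with $\phi$ a real Schwartz function.

By a solution we mean $\gamma(t)=U(t)\gamma_0U(t)^*$, where $U$ is the propagator of $-\Delta+V(t)$, the potential $V\in L^2_{\rm loc}([0,\infty);H^2)$ is real, and $-\Delta V=g\rho[\gamma-\Pi]$. The threshold $k_c$ and the frequency $\omega$ are constructed in Lemma \ref{lem-omega}. Given $a_+=\overline{a_-}\in L^2$ with Fourier support in $\{|k|\le k_c\}$, the associated plasma wave is
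\begin{equation}\label{plasmon}
V_{\pl}(t)=\sum_\pm e^{\mp it\omega(-i\nabla)}a_\pm,\qquad
\widehat Q_{\pl}(t,p,q)=\frac{\Pi(q)-\Pi(p)}{(2\pi)^3}\sum_\pm\frac{e^{\mp it\omega(k)}\,\widehat a_\pm(k)}{\pm\omega(k)-E}.
\end{equation}

\begin{theorem}\label{thm-main}
For each $g>0$ there is $\varepsilon_0>0$ such that, for data \eqref{data} with $\varepsilon\le\varepsilon_0$, equation \eqref{Hartree} has a unique global solution. Its potential satisfies
\begin{equation}\label{decay}
\|V\|_{L^2_tL^\infty_x+L^4_tL^\infty_x}\lesssim\varepsilon,\qquad \lim_{t\to\infty}\|\nabla V(t)\|_{L^4}=0 .
\end{equation}
Moreover, there are $a_\pm$ as above and $Q_\infty\in\fS^2$, of norm $O(\varepsilon)$, such that $V=V_{\pl}+V_1+V_2$ with
\begin{equation}\label{Vasym}
\|V_1\|_{L^2_tH^2_x}+\|V_2\|_{L^\infty_tH^2_x}\lesssim\varepsilon,\qquad\lim_{t\to\infty}\|V_2(t)\|_{H^2}=0,
\end{equation}
and
\begin{equation}\label{scat}
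\lim_{t\to\infty}\big\|\gamma(t)-\Pi-e^{it\Delta}Q_\infty e^{-it\Delta}-Q_{\pl}(t)\big\|_{\fS^2}=0 .
\end{equation}
Finally, $e^{-it\Delta}\gamma(t)e^{it\Delta}$ converges to $\Pi+Q_\infty$ in operator norm.
\end{theorem}

The logarithmic phase found near vacuum in \cite{NY} is absent, because the sea screens moving charges. The long range of the interaction appears instead in the plasma wave, which does not decay in $L^2$ and is in general nonzero (Remark \ref{rem-amp}). We do not obtain pointwise rates of decay, and we do not treat charged perturbations or exchange.

The proof is a contraction argument for $V$. Once the linear response is inverted, the equation reads $\widehat V=g\widehat F/(|k|^2D)$, where $D$ is the dielectric function and $F$ is the rest of the density. Four points need attention.

First, the sea contains infinitely many particles. Since $\Pi+Q=U(\Pi+B)U^*$ is a projection,
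\begin{equation}\label{proj}
Q^{\dg}=(\Pi^\perp-\Pi)Q^2 .
\end{equation}
This identity is familiar from the theory of the Dirac sea \cite{BBHS,HLS}. It reduces the nonlinear terms to one trilinear form $\iint W\langle u,v\rangle$ in Hilbert-valued waves.

Second, this form has resonances, and ordinary Strichartz estimates do not control it in three dimensions. We use angular regularity and spherically averaged estimates, an idea from the work of Guo, Lee, Nakanishi and Wang on the Zakharov system \cite{GLNW}.

Third, $D$ has a logarithmic singularity at the threshold, where the pole meets the continuum. We show that $\omega$ is uniformly convex up to $k_c$, and we prove an averaged estimate that needs no upper bound on $\omega''$. Its gain on thin frequency shells absorbs all losses at the threshold.

Fourth, the factor $|k|^{-2}$ is singular. We cancel it with the conservation laws for mass and momentum, writing the nonlinear force as the divergence of the Maxwell stress. Conservation laws play a related role for the Vlasov--Poisson system in \cite{IPWW}.

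Section \ref{sec-D} studies $D$, and Section \ref{sec-disp} contains the dispersive estimates. The linear response is treated in Section \ref{sec-lin} and the nonlinear density in Section \ref{sec-den}. Section \ref{sec-proof} completes the proof. All constants may depend on $g$.

\section{The dielectric function}\label{sec-D}

Let $\cO=\{(p,q):\Pi(p)\ne\Pi(q)\}$ and $\sigma(k)=2|k|+|k|^2$. Fix $k\neq0$. Slicing by planes orthogonal to $k$ shows that the image of $dq$ on $\{|q|\le1<|q+k|\}$ under $q\mapsto E$ has density
\[
n_k(s)=\frac{\pi}{2|k|}\min\Big\{s,\ 1-\Big(\frac{s-|k|^2}{2|k|}\Big)^2\Big\}_+ .
\]
The other half of $\cO$ gives $n_k(-s)$. The function $n_k$ is positive exactly on the interval $((|k|^2-2|k|)_+,\sigma(k))$, and
\begin{equation}\label{dos}
n_k(s)\lesssim1,\qquad n_k(s)\lesssim|k|^{-2}(\sigma(k)-s)_+,\qquad\int n_k\lesssim\min(1,|k|).
\end{equation}
Define the retarded operator
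\[
(RN)(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}N(s)e^{-i(t-s)\Delta}\,ds,
\]
whose symbol is $(\tau-E+i0)^{-1}$. For $V$ supported in $t\ge0$ and $\Im\tau>0$ we have
\begin{equation}\label{response}
\widehat{\rho[R[V,\Pi]]}=g^{-1}|k|^2(1-D)\widehat V .
\end{equation}
In the rest of this section $k$ stands for $|k|$. With $c_0=g/(4\pi^2)$, the function $D$ is
\begin{equation}\label{D1}
D(\tau,k)=1-\frac{g}{(2\pi)^3k^2}\int_0^\infty\frac{2s\,n_k(s)}{\tau^2-s^2}\,ds
=1-c_0\int_{-1}^1\frac{(1-v^2)\,dv}{(\tau-2kv)^2-k^4}.
\end{equation}
Integration gives Lindhard's formula
\begin{equation}\label{D2}
D=1-\frac{c_0}{4k^3}\Big[L\Big(\frac{\tau-k^2}{2k}\Big)-L\Big(\frac{\tau+k^2}{2k}\Big)\Big],\qquad
L(z)=2z+(1-z^2)\log\frac{z+1}{z-1}.
\end{equation}
Here $L$ is continuous on the closed upper half-plane and vanishes at infinity. Put $\omega_p^2=4c_0/3=2gn_0$.

\begin{lemma}\label{lem-omega}
There is $k_c>0$ such that, for $k>0$, the only zeros of $D$ in $\Im\tau\ge0$ are $\tau=\pm\omega(k)$ with $k\le k_c$. The function $\omega$ extends smoothly and evenly to $(-k_c,k_c)$, with $\omega(0)=\omega_p$ and $\omega(k_c)=\tau_c:=\sigma(k_c)$. Writing $\delta=k_c-k$, we have on $[0,k_c)$
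\begin{equation}\label{omega}
\omega''\gtrsim1,\qquad\omega'\approx k,\qquad r(k):=\tfrac12(\omega(k)-\sigma(k))\approx\frac{\delta}{\log(2+1/\delta)} .
\end{equation}
\end{lemma}

\begin{proof}
By the first formula in \eqref{D1}, $\Im D\ne0$ if $\tau^2\notin\RR$, or if $\tau$ is real and $n_k(|\tau|)>0$. Also $D>1$ if $\tau^2\le(k^2-2k)_+^2$. On $[\sigma(k),\infty)$ the function $D$ increases strictly to $1$, starting from
\[
D(\sigma(k),k)=1-\frac{c_0}{4k^2}\int_{-1}^1\frac{1+v}{1-v+k}\,dv .
\]
This value has positive derivative in $k$ and ranges over $(-\infty,1)$. Its zero defines $k_c$, and the description of the zeros of $D$ follows. The implicit function theorem gives smoothness and the expansion $\omega^2=\omega_p^2+\frac{12}5k^2+O(k^4)$.

Near $(\tau_c,k_c)$, set $\xi=(\tau-\sigma(k))/(2k)$. By \eqref{D2},
\begin{equation}\label{edge}
D=D_0(\xi,k)-\frac{c_0}{4k^3}\,\xi(2+\xi)\log(\xi+i0),
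\end{equation}
where $D_0$ is real analytic, $D_0(0,k_c)=0$ and $\partial_kD_0(0,k_c)>0$. At the zero we therefore have $\xi\log(1/\xi)\approx\delta$, which proves the estimate on $r$.

For convexity, put $z=\tau-2kv$ and $\phi=z^2-k^4$. Both are positive on the curve $\tau=\omega(k)$. Let primes denote derivatives in $k$ along a tangent line to that curve, so that $z''=0$. Then
\[
\tfrac12\phi'^2-\phi\phi''=2k^2(kz'-2z)^2+4k^2\phi,
\qquad\text{hence}\qquad (1/\phi)''\ge4k^2\phi^{-2}.
\]
Differentiating $D(\omega(k),k)=0$ twice gives
\[
\omega''\int_{-1}^1(1-v^2)\,2z\phi^{-2}\,dv=\int_{-1}^1(1-v^2)(1/\phi)''\,dv .
\]
Since $z$ is bounded, $\omega''\gtrsim k^2$. Together with the expansion at zero, this gives $\omega''\gtrsim1$. Finally, convexity and $\omega\ge\sigma$ imply $\omega'(k)\le(\tau_c-\omega(k))/\delta\le\sigma'(k_c)$.
\end{proof}

We extend $\omega$ beyond $k_c$ as a $C^1$ function with $\omega''=1$. Fix an even $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$, and define
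\[
\Lambda_\pm=\one_{k<k_c}\,\zeta\Big(\frac{\tau\mp\omega(k)}{r(k)}\Big),\qquad
d(\tau,k)=\min\big\{1,\ \big||\tau|-\tau_c\big|+|k-k_c|\big\}.
\]
For a small $k_0<\min(1,k_c/2)$, the symbols we need are
\begin{equation}\label{symbols}
m=\frac{g\,\one_{k>k_0}}{k^2D},\qquad M=\frac{g\,\one_{k\le k_0}}{(\tau+ik)^2D}.
\end{equation}

\begin{lemma}\label{lem-symbol}
Let $A$ be $m$ or $(\tau+i)^jM$ with $j=0,1,2$. For real $\tau$,
\begin{equation}\label{Adec}
A=\sum_\pm\frac{b_\pm(k)\Lambda_\pm^2}{\tau\mp\omega(k)}+A_r,\qquad
|b_\pm|\lesssim1,\qquad|A_r|\lesssim\frac{\log(2+1/d)}{\langle k\rangle^2\,d}.
\end{equation}
\end{lemma}

\begin{proof}
Take $b_\pm$ to be the residues. Consider $m$ first. By \eqref{D2}, $D\to1$ as $|\tau|+k\to\infty$ in $\{k\ge k_0\}$. By compactness and symmetry, it suffices to work near $(\tau_c,k_c)$, where $d\approx|\xi|+|\delta|$.

If $\xi\le0$, then \eqref{edge} gives both $|D|\gtrsim|\xi|$ and $|D|\ge c|\delta|-C|\xi|\log(1/|\xi|)$. Hence $|D|\gtrsim d/\log(1/d)$. If $\xi>0$, then $\partial_\tau D\gtrsim1$ and $|\partial_\tau^2D|\lesssim1/\xi$. For $k\ge k_c$ this yields $D\gtrsim d$. For $k<k_c$ it yields $|D|\gtrsim|\tau-\omega|$, which is $\gtrsim d/\log(1/d)$ when $|\tau-\omega|\ge r/2$. When $|\tau-\omega|\le r$ we have $\xi\approx r$ and $d\approx\delta$, and Taylor's formula shows that $1/D$ differs from its polar part by $O(1/r)$. This proves \eqref{Adec} for $m$.

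For $k\le k_0$, put $z=\tau/(2k)$. Then $D=1-c_0\bar\ell/(4k^2)$, where $\bar\ell$ is the mean over $[z-k/2,z+k/2]$ of
\[
\ell(z)=-L'(z)=2z\log\frac{z+1}{z-1}-4 .
\]
The boundary value of $\ell$ is continuous on $\RR\setminus\{\pm1\}$, and its real part tends to $+\infty$ at $\pm1$. It has no zero: it is nonreal for $0<|z|<1$, equal to $-4$ at $0$, and positive for $|z|>1$. So for any fixed $z_0$ and small enough $k_0$, we have $|D|\gtrsim k^{-2}$ on $|z|\le z_0$. On $|z|\ge z_0$ we have $D=1-\omega_p^2\tau^{-2}(1+O(z_0^{-2}))$. Choosing $z_0$ large, we find that $M$ is bounded for $|\tau|\le3\omega_p/4$. For $|\tau|\ge\omega_p/2$, $D$ is a small smooth perturbation of $1-\omega_p^2/\tau^2$. Thus $M$ has two uniformly simple poles there and is $O(\tau^{-2})$ at infinity.
\end{proof}

\section{Dispersive estimates}\label{sec-disp}

Functions in this section take values in a separable Hilbert space $\fh$. Set
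\[
u^\sharp(t,x)=\Big(\int_{SO(3)}|u(t,Ox)|^2\,dO\Big)^{1/2},\qquad\|u\|_{a,b}=\|u^\sharp\|_{L^a_tL^b_x}.
\]
For $b\ge2$ we have $\|u\|_{a,b}\le\|u\|_{L^a_tL^b_x}$. If a kernel $\kappa$ has a radial majorant $\kappa_0$, then $(\kappa*u)^\sharp\le\kappa_0*u^\sharp$. So Bernstein's inequalities hold in these norms.

For smooth phases, estimates like the next one are known with better exponents \cite{GLNW,GHN}. We need a version without upper bounds on the curvature.

\begin{lemma}\label{lem-avg}
Let $\varphi$ be $C^1$ and piecewise $C^2$ on $[1/8,8]$, with $c\le\varphi'\le C$ and $\varphi''\ge c>0$. Let $\widehat f$ be supported in $1/2\le|k|\le2$, and put $u=e^{-it\varphi(|\nabla|)}f$. Then
\begin{equation}\label{avg}
\|u\|_{a,b}\lesssim\|f\|_{L^2}\qquad\text{if}\quad a\ge2,\quad\frac1a<\frac94\Big(\frac12-\frac1b\Big).
\end{equation}
If also $a>2$ and $\widehat f$ is supported in a spherical shell of thickness $\lambda$, the bound improves by a factor $\lambda^{\nu}$, with $\nu=\nu(a,b)>0$.
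\end{lemma}

\begin{proof}
Let $\|f\|_{L^2}=1$. Plancherel's theorem in $t$ and the trace estimate for spheres \cite{AH} give
\begin{equation}\label{kato}
\|u\|_{L^2(\RR\times\{|x|\le\varrho\})}\lesssim\varrho^{1/2}.
\end{equation}
We next bound $u^\sharp$ in $L^2_tL^\infty_x$ on the shell $\varrho\le|x|\le2\varrho$, for large $\varrho$. Put $l=\varrho^{1/2}$ and cover the shell by boundedly overlapping balls $B(x_i,l)$ centered in it. Choose a Schwartz function $\psi$ with compact Fourier support and $|\psi|\ge1$ on $B(0,2)$, and let
\[
u_i=\psi\big((x-x_i)/l\big)\,\psi(x/\varrho)\,u .
\]
By \eqref{kato}, $\sum_i\|u_i\|_{L^2_{t,x}}^2\lesssim\varrho$. Since $\varphi$ is Lipschitz, $\widehat u_i$ is supported where $|\tau-\varphi(|k|)|\lesssim1/l$ and $1/4\le|k|\le4$.

Let $z$ be the coordinate in the direction of $x_i$, and let $x'$ be the orthogonal coordinates. For fixed $k'$, the second derivative of $\varphi(|k|)$ in $k_z$ is at least $\min(\varphi'',\varphi'/|k|)\gtrsim1$. By van der Corput's lemma, the frequency-localized propagator maps $L^1_zL^2_{x'}$ to $L^\infty_zL^2_{x'}$ with norm $O(|t|^{-1/2})$. Let $T$ be a product of smooth cutoffs in $l(\tau-\varphi)$ and in $|k|$, equal to one on the support of $\widehat u_i$. The time kernel of $TT^*$ then has norm at most $Cl^{-1}\langle t/l\rangle^{-2}|t|^{-1/2}$, whose integral is $O(l^{-1/2})$. Hence
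\[
\|(u_i,\partial_zu_i)\|_{L^2_tL^\infty_zL^2_{x'}}\lesssim l^{-1/4}\|u_i\|_{L^2_{t,x}}.
\]
Because $l^2=\varrho$, the part of a sphere $|x|=\text{const}$ inside $B(x_i,l)$ is a graph over $x'$ of bounded slope, contained in a slab of bounded thickness. By the Sobolev inequality in $z$, the $L^2$ norm of $u_i$ on this graph is at most $C\|(u_i,\partial_zu_i)\|_{L^\infty_zL^2_{x'}}$. Summing the squares over $i$, we obtain
\[
\|u^\sharp\|_{L^2_tL^\infty_x(\varrho\le|x|\le2\varrho)}\lesssim\varrho^{-1}l^{-1/4}\varrho^{1/2}=\varrho^{-5/8}.
\]
With \eqref{kato}, H\"older's inequality bounds the $L^2_tL^b_x$ norm on the shell by $C\varrho^{9/(4b)-5/8}$. This is summable over dyadic $\varrho$ when $b>18/5$. A fixed ball is handled by \eqref{kato} and Bernstein's inequality. H\"older's inequality with the $L^\infty_tL^2_x$ bound now gives \eqref{avg}. For the last claim, combine \eqref{avg} at slightly smaller exponents with $\|u\|_{L^\infty_{t,x}}\lesssim\lambda^{1/2}$.
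\end{proof}

Let $\cV_\varphi$ be the space of $u$ for which $e^{it\varphi(|\nabla|)}u$ is bounded and has finite quadratic variation as an $L^2(\RR^3;\fh)$-valued function on $\RR$. We write $\cV$ when $\varphi=|k|^2$, and call $\tau-\varphi$ the modulation. We use the following standard facts \cite{KT,HHK}.

\begin{itemize}
\item[(V1)] The profile $e^{it\varphi}u$ has limits at $\pm\infty$. A bound for free waves in a Banach-valued space $L^a_t$ with $a>2$ extends to $\cV_\varphi$.
\item[(V2)] The part of $u$ with modulation $\gtrsim\lambda$, defined by a smooth cutoff, has $L^2_{t,x}$ norm $\lesssim\lambda^{-1/2}\|u\|_{\cV_\varphi}$. If $u$ has modulation $\lesssim\lambda$, then $\|u\|_{\cV_\varphi}\lesssim\lambda^{1/2}\|u\|_{L^2_{t,x}}$.
\item[(V3)] Bounded multipliers in $k$ act boundedly on $\cV_\varphi$, and so does convolution of the profile with an integrable function of time.
\item[(V4)] The $\cV_\varphi$ norm of the Duhamel integral of $N$ is bounded by $C\sup|\iint\langle\phi,N\rangle|$. The supremum is over step waves $\phi=\sum_i\one_{I_i}(t)e^{-it\varphi}\phi_i$, with finitely many disjoint bounded intervals $I_i$ and $\sum_i\|\phi_i\|_{L^2}^2\le1$. Step waves have $\cV_\varphi$ norm $O(1)$.
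\end{itemize}

Our two spacetime norms are
\[
\|u\|_G=\|u\|_{\frac{12}5,\frac{36}{11}},\qquad\|u\|_S=\|u\|_{6,\frac{18}7}+\|u\|_{4,3}.
\]
All three pairs satisfy the condition in \eqref{avg}, and those in $S$ are Schr\"odinger admissible. The relations $\frac5{12}+\frac5{12}+\frac16=1$ and $\frac{11}{36}+\frac{11}{36}+\frac7{18}=1$ allow H\"older's inequality on $G\times G\times S$.

\begin{lemma}\label{lem-str}
There is $\theta\in(0,1/8)$ with the following property. Let $\varphi=|k|^2$ or $\varphi=\pm\omega$, and let $u\in\cV_\varphi$, with frequencies $|k|\le k_c+1$ in the second case. Then
\begin{equation}\label{str}
\|u\|_S\lesssim\|u\|_{\cV_\varphi},\qquad\|\one_{N\le|k|<2N}u\|_G\lesssim N^{-1/4}\|u\|_{\cV_\varphi}.
\end{equation}
If the frequencies of $u$ lie within a small distance $\lambda$ of a sphere of radius $1$, $k_c$ or $1+k_c$, then
\begin{equation}\label{thin}
\|u\|_{G\cap S}\lesssim\lambda^{4\theta}\|u\|_{\cV_\varphi}.
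\end{equation}
\end{lemma}

\begin{proof}
By (V1) we may consider free waves. By \eqref{omega}, the rescaled phases $N^{-2}\omega(N\cdot)$ satisfy the hypotheses of Lemma \ref{lem-avg} uniformly, and so does $|k|^2$. This gives \eqref{thin} and the bound in $G$, since $\frac32-\frac{10}{12}-\frac{33}{36}=-\frac14$. For $|k|^2$, the bound in $S$ is the usual Strichartz estimate. The same estimate applies to $\omega$ near $k=0$, where the phase is smooth with nondegenerate Hessian. Lemma \ref{lem-avg} covers the remaining frequencies.
\end{proof}

\section{Linear estimates}\label{sec-lin}

For $s\in\{-\theta,2\theta\}$, let $\cX_s$ be the Banach space of potentials
\begin{equation}\label{Xs}
W=W_r+\sum_\pm\Lambda_\pm\delta^{-s}v_\pm,\qquad
\|W\|_{\cX_s}=\inf\Big\{\|\langle k\rangle d^{\frac12+s}\widehat W_r\|_{L^2}+\sum_\pm\|v_\pm\|_{\cV_{\pm\omega}}\Big\}.
\end{equation}
Solutions will lie in $\cX_{-\theta}\subset\cX_{2\theta}$. Sources are measured against two kinds of \emph{test functions}, both of norm $O(1)$ in $\cX_{2\theta}$:
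\begin{itemize}
\item Schwartz functions $W$ with $\|\langle k\rangle d^{\frac12+2\theta}\widehat W\|_{L^2}\le1$;
\item $W=\Lambda_\pm\delta^{-2\theta}\phi$, where $\phi$ is a step wave for $\pm\omega$ with no frequencies near $|k|=k_c$.
\end{itemize}
Test functions decay rapidly in time. Let $\|F\|_*$ be the supremum of $|\iint F\overline W|$ over them. Bounded multipliers in $k$ are bounded for this norm.

Fix a small $\lambda_0$. We cut a representation \eqref{Xs} into the following \emph{pieces}, where $\lambda\in2^{-\mathbb N}\lambda_0$.
\begin{itemize}
\item The \emph{regular piece} $W_0=\one_{d>\lambda_0}W_r$ lies in $L^2_tH^1_x$.
\item The \emph{edge pieces} $\one_{\lambda/2<d\le\lambda,\ \pm\tau>0}W_r$ have $L^2$ norm $\lesssim\lambda^{-1/2-s}\|W\|_{\cX_s}$.
\item The \emph{pole pieces} are the restrictions of $\Lambda_\pm\delta^{-s}v_\pm$ to $\lambda/2<\delta\le\lambda$, and to $\delta>\lambda_0$.
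\end{itemize}
By (V2) and (V3), a piece with parameter $\lambda$ has $\cV_{\pm\omega}$ norm $\lesssim\lambda^{-s}\|W\|_{\cX_s}$. Using Lemma \ref{lem-str} and summing $\lambda^{4\theta-s}$, we get
\begin{equation}\label{Wdec}
W=W_0+W_o,\qquad\|W_0\|_{L^2_tH^1_x}+\|W_o\|_S+\|\nabla W_o\|_G\lesssim\|W\|_{\cX_{2\theta}},
\end{equation}
with $\widehat W_o$ supported in $\{|k|\le k_c+1,\ |\tau|\ge\omega_p/2\}$. If $s=-\theta$, the series for $W_o$ also converges in $L^\infty_tL^2_x$.

For waves we use the sum space $\cY=\cV+\cZ$, where
\[
\|u\|_{\cZ}=\inf\big\{\|z\|_{G\cap S}:\ u=\dv z,\ \ z\text{ has spatial frequencies}\le k_c+2\big\}.
\]
An operator in $\fS^2$ is viewed, through its kernel, as a function of $x$ with values in $\fh=L^2_y$. For operator-valued $Y(t)$ we define
\[
\|Y\|_{\cV}=\|Ye^{it\Delta}\|_{\cV},\qquad\|Y\|_{\cY}=\|Ye^{it\Delta}\|_{\cY}+\|Y^*e^{it\Delta}\|_{\cY},
\]
with the norms of $\fh$-valued functions on the right. Thus $\|Y\|_{\cV}$ measures the quadratic variation of $e^{-it\Delta}Ye^{it\Delta}$ in $\fS^2$, and $\|Y\|_{\cY}\lesssim\|Y\|_{\cV}$.

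For a multiplier $\beta(p,q)$, let $W_\beta$ be the operator with kernel $(2\pi)^{-3}\one_{\cO}\,\beta\,\widehat W(t,p-q)$. The choice $\beta=\Pi(q)-\Pi(p)$ gives $[W,\Pi]$. Note that $|p|+|q|\lesssim\langle k\rangle$ on $\cO$.

\begin{lemma}\label{lem-resp}
Let $|\beta|\lesssim\langle k\rangle$ on $\cO$. Consider the following two cases:
\begin{enumerate}
\item[(i)] $s=-\theta$, $\|W\|_{\cX_{-\theta}}\le1$, $W=0$ for $t<0$, and $Z=RW_\beta$;
\item[(ii)] $s=2\theta$, $W$ is a test function, and $Z=R^*W_\beta$.
\end{enumerate}
Then $\|Z\|_{\cY}\lesssim1$. In $L^\infty_t\fS^2$, a piece with parameter $\lambda$ contributes $O(\lambda^{-s}\log(1/\lambda))$ to $Z$, and the other pieces contribute $O(1)$.
\end{lemma}

\begin{proof}
\emph{The regular piece.} For an interval $I$, the kernel of $\int_Ie^{-it\Delta}W_\beta e^{it\Delta}dt$ is a constant times $\one_{\cO}\,\beta\,\widehat{\one_IW}(E,k)$. Hence
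\begin{equation}\label{interval}
\Big\|\int_Ie^{-it\Delta}W_\beta e^{it\Delta}dt\Big\|_{\fS^2}^2
\lesssim\iint n_k(|\tau|)\langle k\rangle^2|\widehat{\one_IW}|^2\,d\tau dk\lesssim\|W\|_{L^2(I;H^1)}^2 .
\end{equation}
So the regular piece gives an element of $\cV$ of norm $O(1)$.

For the other pieces, let $\widetilde Z(t,x)\in L^2_q$ be the function whose spatial Fourier transform is $k\mapsto\widehat Z(t,q+k,q)$. By Plancherel's theorem, $\|Z(t,x,\cdot)\|_{L^2}$ is a constant multiple of $\|\widetilde Z(t,x)\|_{L^2_q}$. Moreover, $Z$ is the $x$-divergence of the kernel with transform $-ip|p|^{-2}\widehat Z$. To bound $Z$ in $\cZ$, it therefore suffices to apply Lemma \ref{lem-str} after multiplying $\widehat Z$ by a factor of size at most
\[
w=1+|p|^{-1}+|q|^{-1}.
\]
For $Z^*$ one exchanges $p$ and $q$. If $(p,q)\in\cO$ and $\min(|p|,|q|)\le1/2$, then $\sigma(k)-E\ge|k|$. So \eqref{dos} gives, for $|k|\approx k_c$ and small $h>0$,
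\begin{equation}\label{logint}
\int\frac{\one_{\cO}\,w^2\,dq}{(h+\sigma(k)-E)^2}\lesssim\log\frac1h .
\end{equation}
We also have $\int\one_{\cO}w^2dq\lesssim|k|$ for all $k$. By symmetry, we consider only pieces with $\tau>0$.

\emph{Edge pieces.} Here $|\tau-\sigma(k)|\le C\lambda$. Split $\cO$ into the cap $\{\sigma(k)-E\le2C\lambda\}$ and its complement. On the cap $n_k(E)\lesssim\lambda$, so \eqref{interval} bounds its contribution in $\cV$ by $C\lambda^{1/2}\lambda^{-1/2-s}$. On the cap we also have $|q|=1+O(\lambda)$ and $|p|=1+k_c+O(\lambda)$. By \eqref{thin}, this contribution and its adjoint have $\cZ$ norm $O(\lambda^{4\theta-s})$.

Off the cap, $|\tau-E|\gtrsim\lambda+\sigma(k)-E$, and we divide by $\tau-E$. By \eqref{logint} and (V2), the resulting $\widetilde Z$, with the weight $w$, has $\cV_\omega$ norm $O(\lambda^{-s}\log(1/\lambda))$. By \eqref{thin}, the $\cZ$ norm is $O(\lambda^{4\theta-s}\log(1/\lambda))$.

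\emph{Pole pieces.} On $\cO$ we have $\omega(k)-E\ge2r(k)$. The multiplier $\Lambda_+/(\tau-E)$ thus acts on the profile of $v_+$ by convolution in time, with a kernel bounded by
\[
C(\omega(k)-E)^{-1}\,r(k)\langle r(k)t\rangle^{-2}.
\]
For $\delta\approx\lambda$, \eqref{logint} gives the same bounds as off the cap. For $\delta>\lambda_0$ and $|k|\approx N$, the weighted $\widetilde Z$ has $\cV_\omega$ norm $O(N^{1/2})$. By \eqref{str}, the $\cZ$ norm is $O(N^{1/4})$.

All these bounds are summable. It remains to check that the sum of the contributions is $Z$. In case (ii) this holds because $W\mapsto R^*W_\beta$ is continuous from $L^2_tH^1_x$ to $\cV$. In case (i) the sum converges in $L^\infty_t\fS^2$ and solves the same equation as $Z$, so the difference is a free solution. For each contribution, a smooth average of its free profile over $[-2T,-T]$ tends weakly to zero as $T\to\infty$. Indeed, either that profile vanishes at $-\infty$, or the Fourier support is separated from $\tau=E$. Hence the free solution is zero.
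\end{proof}

For $F$ supported in $t\ge0$ and $A$ as in Lemma \ref{lem-symbol}, we denote by $AF$ the function supported in $t\ge0$ whose transform in $\Im\tau>0$ is $A\widehat F$.

\begin{lemma}\label{lem-inv}
We have $\|AF\|_{\cX_{-\theta}}\lesssim\|F\|_*$.
\end{lemma}

\begin{proof}
The first family of test functions gives $\|\langle k\rangle^{-1}d^{-\frac12-2\theta}\widehat F\|_{L^2}\lesssim\|F\|_*$. For $|k|\notin\{0,k_c\}$, subtracting the polar parts from $A(\cdot,k)$ leaves a bounded holomorphic function on the upper half-plane. So $AF$ is given by \eqref{Adec}, with each $(\tau\mp\omega)^{-1}$ read as a Duhamel integral from $-\infty$. The bound on $A_r$ yields
\[
\|\langle k\rangle d^{\frac12-\theta}A_r\widehat F\|_{L^2}\lesssim\|F\|_*.
\]
The polar terms equal $\Lambda_\pm b_\pm\delta^{2\theta}v_\pm$, where $v_\pm$ is the Duhamel integral of $\delta^{-2\theta}\Lambda_\pm F$. By (V4) and the second family of test functions, $\|v_\pm\|_{\cV_{\pm\omega}}\lesssim\|F\|_*$.
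\end{proof}

\section{Density estimates}\label{sec-den}

We first explain how angular regularity enters. Rotations act on functions of $x$, and on both variables of a kernel. The operator $1-\Omega\cdot\Omega$ is inverted by averaging over rotations against a function $K$ on $SO(3)$, with
\[
\|K\|_{L^2}^2=\sum_{l\ge0}\frac{(2l+1)^2}{(1+l(l+1))^2}<\infty .
\]
Thus, if $h=(1-\Omega\cdot\Omega)f$, then
\begin{equation}\label{ang}
f=K*h,\qquad|f(t,x)|\lesssim h^\sharp(t,x).
\end{equation}
This average commutes with radial multipliers and preserves the divergence structure. Any decomposition of $h$ therefore gives one of $f$, whose terms are bounded pointwise as in \eqref{ang}. It follows that H\"older's inequality in the norms $\|\cdot\|_{a,b}$ applies to an integral of three factors, at the cost of two angular derivatives on any one of them.

\begin{lemma}\label{lem-tri}
Uniformly over bounded intervals $I$,
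\[
\Big|\int_I\int W\langle u,v\rangle_{\fh}\,dxdt\Big|\lesssim\|W\|_{\cX_{2\theta}}\|u\|_{\cY}\|v\|_{\cY},
\]
provided that $1-\Omega\cdot\Omega$ is applied to one of the three factors on the right. That factor may be chosen freely.
\end{lemma}

\begin{proof}
Multiplication by $\one_I$ is bounded on $\cY$, so we absorb it into $u$ and $v$. Note that $\cY\subset S$, and decompose $W$ as in \eqref{Wdec}. The term $W_0$ is controlled by $\|W_0\|_{2,3}\|u\|_{4,3}\|v\|_{4,3}$. We turn to $W_o$.

Suppose that $v=\dv z\in\cZ$. Only bounded frequencies of $u$ contribute, and for these $\nabla u\in G$ by \eqref{str}. Integration by parts gives the bound
\[
\|\nabla W_o\|_G\|u\|_S\|z\|_G+\|W_o\|_S\|\nabla u\|_G\|z\|_G .
\]
The case $u\in\cZ$ is symmetric, so we may assume $u,v\in\cV$.

Fix $\eta$ with $4\eta^2=\omega_p/10$. Suppose that $u$ has frequencies above $2\eta$, so that $u\in G$. Split $W_o$ smoothly into a part with frequencies below $\eta$ and a remainder. The remainder lies in $G$, and we put $v$ in $S$. The first part lies in $S$. It interacts only with frequencies of $v$ above $\eta$, and these lie in $G$. The same argument applies with $u$ and $v$ exchanged.

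We are left with $u$ and $v$ of frequency at most $2\eta$. Split each of them smoothly at modulation $\omega_p/10$. The product of the two low-modulation parts has time frequency at most $2\omega_p/5$. Since $W_o$ has $|\tau|\ge\omega_p/2$, this term vanishes. In every other term, one wave has finite $\|\cdot\|_{2,3}$ norm by (V2) and Bernstein's inequality. We estimate the other two factors in $\|\cdot\|_{4,3}$.
\end{proof}

Let $X$ be the Banach space of real potentials that vanish for $t<0$, with norm
\[
\|V\|_X=\sum_{|\alpha|\le3}\big(\|\Omega^\alpha V\|_{\cX_{-\theta}}+\|\nabla\Omega^\alpha V\|_{\cX_{-\theta}}\big).
\]
Then $X\subset L^2_tH^2_x+L^\infty_tH^2_x$. For $V\in X$ with propagator $U$, set
\[
Q=U(\Pi+B)U^*-\Pi,\qquad u_j=Uf_j,
\]
extended by zero to $t<0$, and regard $u=(u_j)$ as $\ell^2$-valued. Duhamel's formula gives $Q=Q_1+Q_2$, where
\begin{equation}\label{Qeq}
Q_1=R[V,\Pi],\qquad Q_2=\one_{t\ge0}\,e^{it\Delta}Be^{-it\Delta}+R[V,Q].
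\end{equation}
Define
\[
Y=U\gamma_0U^*-\Pi=Q_1+Y_2,\qquad Y_2=Q_2+\sum_js_j|u_j\rangle\langle u_j|,\qquad F=\rho[Y_2].
\]
Write $\Sigma=\Pi^\perp-\Pi$. Expanding $(\Pi+Q)^2=\Pi+Q$ proves \eqref{proj}. Since $Q_1$ is off-diagonal, it follows that
\begin{equation}\label{Fdec}
F=\rho[Q_2^{\od}]+\big\langle Q(x,\cdot),(\Sigma Q)(x,\cdot)\big\rangle_{L^2}+\sum_js_j|u_j|^2 .
\end{equation}

At low frequencies we need a second formula for $F$. We have
\[
i\partial_tY_2-[-\Delta,Y_2]=[V,Y]+i\delta_{t=0}(\gamma_0-\Pi).
\]
Take the Fourier transform, multiply by $\tau+E+2i|k|$, and take densities. We use the identities
\[
\rho[[V,Y]]=0,\qquad\rho\big[[-\Delta,[V,Y]]\big]=-2\dv(\rho[Y]\nabla V).
\]
For bounded $k$ the momentum integrals converge absolutely, because $V$, $u$ and the kernel of $Q$ have $H^2$, $H^1$ and $H^1$ regularity respectively. With $\beta_0=(E/|k|+i)^2$, the result is
\begin{equation}\label{moments}
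(\tau+i|k|)^2\widehat F=|k|^2\widehat{\rho[\beta_0Y_2]}-2\big(\dv(\rho[Y]\nabla V)\big)^{\wedge}+i(\tau+2i|k|)\widehat\rho_0+i\widehat\rho_1 .
\end{equation}
Let $T=\nabla V\otimes\nabla V-\frac12|\nabla V|^2\,\mathrm{Id}$ be the Maxwell stress, so that $\dv T=\Delta V\,\nabla V$. Define $F^\flat$ by
\begin{equation}\label{Fflat}
\widehat{F^\flat}=\one_{|k|\le k_0}\Big\{\widehat{\rho[\beta_0Y_2]}-\frac2g\,\frac{k\cdot\widehat Tk}{|k|^2}+\frac{i(\tau+2i|k|)\widehat\rho_0+i\widehat\rho_1}{|k|^2}\Big\}.
\end{equation}
The expression in braces is $|k|^{-2}$ times the right side of \eqref{moments}, with $\rho[Y]$ replaced by $-\Delta V/g$. Our iteration map is
\[
\Phi(V)=mF+MF^\flat .
\]
Its values are real and vanish for $t<0$.

\begin{lemma}\label{lem-Phi}
If $\varepsilon$, $\|V\|_X$ and $\|V'\|_X$ are sufficiently small, then
\[
\|\Phi(V)\|_X\lesssim\varepsilon+\|V\|_X^2,\qquad
\|\Phi(V)-\Phi(V')\|_X\lesssim(\varepsilon+\|V\|_X+\|V'\|_X)\|V-V'\|_X .
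\]
\end{lemma}

\begin{proof}
Let $\cD$ range over $\Omega^\alpha$, $\nabla_x\Omega^\alpha$ and, for kernels, $\nabla_y\Omega^\alpha$, with $|\alpha|\le3$. When $\cD$ falls on a product, one factor receives at most one angular derivative. That factor can take the two extra derivatives required in Lemma \ref{lem-tri}. Put $e_0=\varepsilon+\|V\|_X$.

\emph{Step 1: the flow.} Apply Lemma \ref{lem-tri} in the $x$ variable for $VQ$ and in the $y$ variable for $QV$. This gives
\begin{equation}\label{pair}
\Big|\int_I\Tr\big(\phi^*\cD[V,Q]\big)dt\Big|\lesssim\|\phi\|_{\cY}\|V\|_X\sum_{\cD'}\|\cD'Q\|_{\cY}.
\end{equation}
By (V4), it follows that $\|\cD R[V,Q]\|_{\cV}\lesssim\|V\|_X\sum_{\cD'}\|\cD'Q\|_{\cY}$. Lemma \ref{lem-resp}(i) bounds $\cD Q_1$ and $\cD\Sigma Q_1$ in $\cY\cap L^\infty_t\fS^2$ by $C\|V\|_X$. We can therefore solve \eqref{Qeq} for $Q_2$ by a Neumann series. The result is the true $Q_2$, by uniqueness in $L^\infty_{\rm loc}\fS^2$. The equation for $u$ is treated in the same way. Since $\Sigma$ is bounded on $\cV$, we obtain
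\begin{equation}\label{flow}
\|\cD Q_2\|_{\cV}+\|\cD Q\|_{\cY\cap L^\infty_t\fS^2}+\|\cD\Sigma Q\|_{\cY}\lesssim e_0,\qquad\|\cD u\|_{\cV}\lesssim\varepsilon^{1/2}.
\end{equation}

\emph{Step 2: the diagonal terms.} By Lemma \ref{lem-tri} and \eqref{flow}, the last two terms of \eqref{Fdec} contribute $O(e_0^2+\varepsilon)$ to $\|\cD F\|_*$. With $\hat k=k/|k|$ we have
\[
\beta_0=4(\hat k\cdot p)(\hat k\cdot q)+2i\,\hat k\cdot(p+q)+|k|^2-1 .
\]
So for $|k|\le k_0$, the function $\rho[\beta_0Y_2^{\dg}]$ is a sum of bounded multipliers applied to products with at most one derivative on each factor. It obeys the same bound.

\emph{Step 3: the off-diagonal terms.} Let $|\beta|\lesssim\langle k\rangle$ on $\cO$. This includes $1$, the components of $k$, and $\one_{|k|\le k_0}\beta_0$. For a test function $W$, let $Z=R^*W_{\bar\beta}$. By duality,
\[
\Big|\iint\overline W\rho[\beta\,\Omega^\alpha Q_2^{\od}]\Big|
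\le\big|\Tr(Z(0)^*\Omega^\alpha B)\big|+\Big|\int_0^\infty\Tr\big(Z^*\Omega^\alpha[V,Q]\big)dt\Big|.
\]
The last term is $O(e_0\|V\|_X)$ by \eqref{pair} and Lemma \ref{lem-resp}(ii). By \eqref{eps}, the part of $\Omega^\alpha B$ with $||k|-k_c|\le\lambda$ has $\fS^2$ norm $O(\varepsilon\lambda^{1/2})$. Lemma \ref{lem-resp} then bounds the first term by
\[
C\varepsilon\Big(1+\sum_\lambda\lambda^{\frac12-2\theta}\log\frac1\lambda\Big)\lesssim\varepsilon .
\]

\emph{Step 4: the Maxwell stress and the data.} Lemma \ref{lem-inv} applies to $(\tau+i)M$. So it suffices to bound $\one_{|k|\le k_0}(\tau+i)^{-1}\Omega^\alpha T$ in $\|\cdot\|_*$. Move this multiplier onto a test function, and call the result $\widetilde W$. By \eqref{Wdec} and the inequalities of Young and Bernstein, $\|\widetilde W\|_{a,b}\lesssim1$ for all $a\ge6$ and $b\ge18/7$.

By \eqref{Wdec} again, each factor $\nabla V$ in $T$ lies in $L^2_{t,x}+G$. We use H\"older's inequality with
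\[
(a,b)=(\infty,\infty),\qquad(12,36/7),\qquad(6,18/7),
\]
according as zero, one or two of the factors lie in $G$. This gives the bound $C\|V\|_X^2$.

The last term of \eqref{Fflat} has the form $\sum_{j=1,2}(\tau+i)^j\widehat F_j$, where $F_j=\one_{t\ge0}e^{-t}h_j$ and $h_j$ has frequencies $|k|\le k_0$. By \eqref{eps}, $\|\Omega^\alpha F_j\|_*\lesssim\|\Omega^\alpha h_j\|_{L^2}\lesssim\varepsilon$.

The multipliers $m$ and $M$ commute with $\cD$, so Lemma \ref{lem-inv} gives the first estimate of the lemma. For the second, subtract the equations for $V$ and $V'$. Step 1 bounds the differences of $Q$ and of $u$, in the norms of \eqref{flow}, by $C\|V-V'\|_X$ and $C\varepsilon^{1/2}\|V-V'\|_X$ respectively. Every term in Steps 2--4 is bilinear or independent of $V$, and the estimate follows.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\emph{Existence.} By Lemma \ref{lem-Phi}, $\Phi$ has a fixed point with $\|V\|_X\lesssim\varepsilon$. We must show that
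\[
e=\rho[Y]+g^{-1}\Delta V\in L^2_{\rm loc}([0,\infty);L^2)
\]
vanishes. By \eqref{response}, $\widehat e=\widehat F-g^{-1}|k|^2D\widehat V$. This is zero for $|k|>k_0$, by the definition of $m$. For $|k|\le k_0$, comparing \eqref{moments} and \eqref{Fflat} gives $(\tau+i|k|)^2\widehat e=-2(\dv(e\nabla V))^\wedge$. Therefore
\[
e(t)=2\int_0^t(t-s)\exp\big(-(t-s)|\nabla|\big)\,\one_{|\nabla|\le k_0}\dv(e\nabla V)(s)\,ds .
\]
Bernstein's inequality gives $\|e(t)\|_{L^2}\lesssim t\int_0^t\|\nabla V\|_{L^2}\|e\|_{L^2}\,ds$. Hence $e=0$ by Gronwall's lemma.

\emph{Uniqueness.} Let $V,V'$ be two solutions, and work on a bounded time interval. Since $H^2$ functions are multipliers on $H^1$, Duhamel's formula bounds the differences of $\langle\nabla\rangle Q$ in $\fS^2$ and of $u$ in $H^1$ by $C\int_0^t\|V-V'\|_{H^2}$. By \eqref{proj}, the same bound holds in $L^2$ for the differences of $\rho[Y]$ and of $\one_{|k|\le1}\rho[(E/|k|)^2Y]$. Poisson's equation then controls $V-V'$ in $H^2$ for $|k|\ge1$. For $|k|\le1$, the computation leading to \eqref{moments}, applied to $Y$, gives
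\[
(\partial_t^2+\omega_p^2)\widehat V=-g\,\big(\rho[(E/|k|)^2Y]\big)^\wedge+2\,\hat k\cdot\widehat T\hat k .
\]
The initial values are determined by $\rho_0$ and $\rho_1$. Estimating the difference of the stresses in $L^1_x$, we arrive at
\[
\|(V-V')(t)\|_{H^2}\le\int_0^th(s)\|(V-V')(s)\|_{H^2}\,ds,\qquad h\in L^2_{\rm loc}.
\]
Thus $V=V'$.

\emph{The potential.} Represent $V$ as in \eqref{Xs} with $s=-\theta$. Since $V$ is real, we may take $v_-=\overline{v_+}$. By (V1) we can define
\[
a_\pm=\one_{|k|<k_c}\,\delta^\theta\lim_{t\to\infty}e^{\pm it\omega}v_\pm(t).
\]
Let $V_1$ be the regular piece. Its high frequencies are those of $V$, so it is $O(\varepsilon)$ in $L^2_tH^2_x$. The other pieces have bounded frequencies, and their sum converges in $L^\infty_tL^2_x$. An edge piece is square integrable and band-limited in time, so it tends to zero in $L^2_x$. On a pole piece, $\Lambda_\pm$ convolves the profile with a kernel of integral one, which does not change its limit. This proves \eqref{Vasym}.

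The first bound in \eqref{decay} follows from \eqref{Wdec}, \eqref{ang} and Bernstein's inequality at bounded frequencies, and from $H^2\subset L^\infty$ at high frequencies. In the same way $\nabla V\in L^2_tL^4_x+L^4_tL^4_x$. By \eqref{flow} and \eqref{proj}, the density $\rho[Y]$ is bounded in $L^2$ and the current of $Y$ is bounded in $L^{3/2}+L^2$. So $\nabla V$ is bounded in $L^6$ and, by the continuity equation, Lipschitz in time with values in $L^{3/2}+L^2$. It is therefore uniformly continuous in $L^4$, and the limit in \eqref{decay} follows.

\emph{The density operator.} By \eqref{flow} and (V1), $e^{-it\Delta}Q_2e^{it\Delta}$ converges in $\fS^2$ and $e^{-it\Delta}u$ converges in $L^2$. For $Q_1$ we use the decomposition in the proof of Lemma \ref{lem-resp}, which converges in $L^\infty_t\fS^2$.

The regular piece and the caps give elements of $\cV$, which are asymptotically free. The remaining edge contributions are square integrable and band-limited in time, so they tend to zero in $\fS^2$. A pole contribution is a time convolution of the profile of $v_\pm$. Its limit is obtained by evaluating the symbol at $\tau=\pm\omega(k)$, and the sum of these limiting waves is $Q_{\pl}$. Adding up the free limits defines $Q_\infty$ and proves \eqref{scat}.

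Finally, each of the two terms of $\widehat Q_{\pl}$ has the form $e^{\mp it\omega(k)}f(k,q)$ with $f\in L^2$. Approximate $f$ by finite sums of products $\widehat f_1(k)f_2(q)$, with $f_2$ bounded and $\widehat f_1\in C_c^\infty(0<|k|<k_c)$. Such a product corresponds to a constant multiple of the operator $(e^{\mp it\omega}f_1)(x)\,f_2(-i\nabla)$, whose norm tends to zero by stationary phase. Hence $Q_{\pl}(t)\to0$ in operator norm. This completes the proof. \qed

\begin{remark}\label{rem-amp}
The potential $\Phi(0)$ solves the linearized problem, and Lemma \ref{lem-Phi} gives $\|V-\Phi(0)\|_X\lesssim\varepsilon^2$. If $Y_0=\gamma_0-\Pi$ has a Schwartz kernel, taking the residue at the pole shows that, for $|k|<k_c$,
\[
\widehat a_+(k)=\frac{g}{|k|^2\,\partial_\tau D(\omega(k),k)}\int\frac{\widehat Y_0(q+k,q)}{\omega(k)-E+i0}\,dq+O_{L^2}(\varepsilon^2).
\]
Thus the linear plasmons of \cite{NYplasmons} persist for all time in the nonlinear evolution, with an amplitude that changes only at second order.
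\end{remark}

\end{document}
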